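\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ord}{ord}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{Heights on elliptic curves over function fields of given gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve with non-constant $j$-invariant over the function field $K$ of a curve. We study whether every point of infinite order in $E(K)$ has canonical height at least $c\deg j/\gon K$, where $\gon K$ is the gonality. This inequality contains the function field conjectures of Lang and Lehmer, and its dependence on the gonality is best possible. First, we prove it in every characteristic $p\geq5$ when $j$ is separable, with $c=(2p)^{-20}$. Secondly, we prove it over the complex numbers under a condition of Szpiro type on the field generated by $j$ and the point. The complex case without this condition is left open.
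\end{abstract}

\section{Introduction.}

Let $K$ be the function field of a smooth projective curve over a field $k$, and let $E/K$ be an elliptic curve with non-constant $j$-invariant. We write $\deg j=[K:k(j)]$ and normalize the canonical height of $P\in E(K)$ as
$$h_K(P)=\lim_{n\to\infty}n^{-2}\deg x(nP).$$
The ratio $h_K(P)/\deg j$ does not change when $K$ is enlarged.

Lang conjectured that this ratio is bounded below, for points of infinite order, in terms of $K$ alone. Hindry and Silverman \cite{hs1} proved this in characteristic 0, with a constant that decays exponentially in the genus of $K$; see \cite{nas} for positive characteristic. Lehmer's problem fixes $E/K$ and asks for a lower bound of order $[K(P):K]^{-1}$ for algebraic points $P$. A bound of order $[K(P):K]^{-2}$ was obtained in \cite{hs2} and made explicit by Silverman \cite{sil}.

The \emph{gonality} $\gon K$ is the least degree of a non-constant function in $K$. By a theorem of Abramovich \cite{abr}, a torsion point of order $N$ in characteristic 0 forces $\gon K\gg N^2$. Looper and Yap \cite{ly} recently obtained uniform bounds for torsion and small points of abelian varieties in characteristic 0, with the gonality in place of the genus; see also Gao and Gu \cite{gg}.

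For points of infinite order the strongest bound one can hope for is
\begin{equation}\label{main}
h_K(P)\geq c\,\frac{\deg j}{\gon K}.
\end{equation}
Indeed, dividing a point by $n$ divides $h_K(P)/\deg j$ by $n^2$ and multiplies the gonality by at most $n^2$. Since $\gon K(P)\leq[K(P):K]\gon K$, the inequality (\ref{main}) answers the questions of Lang and Lehmer at once. We consider two problems:

1) Prove (\ref{main}) in positive characteristic.

2) Prove (\ref{main}) in characteristic 0.

Problem 1) is solved in Theorem \ref{tp} for all $p\geq5$ and all curves for which $K/k(j)$ is separable.

Our solution of 2), Theorem \ref{t0}, is partial. Let $K_0\subseteq K$ be the field generated by $j$ and the Weber function of $P$, let $g$ be its genus and let $s$ be the number of poles of $j$ in it. We prove (\ref{main}) when $2g-2+s>\frac14[K_0:\C(j)]$, with a constant that depends on the margin and is absolute once $\frac14$ is replaced by $\frac13$. Szpiro's inequality for semistable curves gives only $\frac16$, and we do not know how to remove the condition.

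In both cases we regard $(E,P)$ as a curve on a fixed elliptic modular surface. If a function of small degree exists on this curve and the height is small, then the arithmetic genus of the graph of the function is small. In characteristic 0 this contradicts our hypothesis. In characteristic $p$ we make the arithmetic genus large by joining two curves that touch each other above the supersingular points.

Several ingredients come from elsewhere. Bounding gonality through Seshadri-type estimates is an idea used by Bakker and Tsimerman \cite{bt}. Separation of Frobenius jets was studied by Musta\c t\u a and Schwede \cite{ms}. Our use of supersingular points on modular curves is a variant of Ogg's \cite{ogg}, and comparing a point with its Frobenius conjugate goes back to Dobrowolski \cite{dob}.

\section{Curves on the Hesse surface}

In this section $k$ is either $\C$ or an uncountable algebraically closed field of characteristic $p\geq5$. Let $\mu:Y_0\to\PP^1$ be the rational elliptic surface
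$$x_0^3+x_1^3+x_2^3=3\mu\,x_0x_1x_2,$$
with zero section $O=(1:-1:0)$ and fibre class $F$. It has four singular fibres, all of type $I_3$. We have $K_{Y_0}=-F$ and $O^2=-1$, and $j$ has degree 12 as a function of $\mu$. The union $U$ of the smooth fibres is the universal elliptic curve with full level 3 structure.

In characteristic $p$ put $q=p^2$ and let $r=\pm p\equiv1\pmod3$. By the mass formula there are $p-1$ supersingular fibres. A supersingular curve has a model over $\F_q$ with Frobenius endomorphism $[r]$, and all 3-torsion points of this model are rational. Hence \emph{each supersingular fibre lies over a point of $\F_q$, and the $q$-Frobenius acts on it as $[r]$.}

By a \emph{model} we mean a surface $Y$ obtained from $Y_0$ by successively blowing up nodes of the reduced boundary $B=Y\setminus U$. On every model
\begin{equation}\label{logK}
K_Y+B\sim3F.
\end{equation}
Along a singular fibre, $Y_0$ is a Tate curve \cite[VII]{dr}. Formally it is the quotient by $z\mapsto t^3z$ of the toric surface with coordinates $(t,z)$ whose fan has the rays $(1,i)$, $i\in\Z$. Blowing up a node inserts the sum of two adjacent primitive vectors, and every rational ray in the half plane can be inserted in this way. This has two consequences. First, multiplication by $n$, which is $(t,z)\mapsto(t,z^n)$, extends to a morphism $[n]:Y\to Y_0$ on any model whose fans contain all the rays $(n,i)$. Secondly, a branch of a curve avoids the nodes of $B$ exactly when $(\ord t,\ord z)$ lies on a ray of the fan. So the closure of a given curve in $U$ avoids the nodes on a suitable model.

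We call a reduced closed curve $T$ in $U$ or in $U\times\PP^1$ \emph{horizontal} if $\mu$ is non-constant on each component. Suppose first that $T$ is irreducible, with smooth projective model $S$ of genus $g$. The map to $U$ defines an elliptic curve over $k(S)$ and a point $P$ on it. Let $s$ be the number of points of $S$ above the singular fibres, and put
$$d(T)=[k(S):k(\mu)],\qquad h(T)=h_{k(S)}(P),\qquad e(T)=2g-2+s.$$
For reducible $T$ we add these numbers over the components. Finally, let $\delta(T)$ be the length of $\widetilde\OO_T/\OO_T$, where $\widetilde\OO_T$ is the normalization, and put
$$\nu(T)=e(T)-3d(T)+2\delta(T).$$
Let $\overline T$ be the closure of $T$ in $Y$ or $Y\times\PP^1$ and let $f:\overline T\to Y$ be the projection. By (\ref{logK}), each component contributes at most $3d-s$ to $\deg f^*K_Y$. Therefore
\begin{equation}\label{nu}
\nu(T)\leq-2\chi(\OO_{\overline T})-\deg f^*K_Y.
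\end{equation}

\begin{lemma}\label{lH}
Let $Y$ be a model on which $[n]$ is a morphism, and let $H=[n]^*(O+F)$. Then $H$ is nef and $H^2=H\cdot F=n^2$. For every horizontal curve $T$,
$$n^2h(T)\leq2\deg f^*H\leq n^2h(T)+3d(T).$$
If $T$ is irreducible and $h(T)>0$, then also $\deg f^*H\geq d(T)$.
\end{lemma}
\begin{proof}
The divisor $O+F$ is nef, since $(O+F)\cdot O=0$, and $(O+F)^2=(O+F)\cdot F=1$. This gives the first assertion.

For the rest we may assume that $T$ is irreducible. The minimal elliptic surface over $S$ has holomorphic Euler characteristic $d=d(T)$ and fibres of type $I_m$ with $\sum m=12d$. We have $\deg f^*H=(nP\cdot O)+d$. The height formula \cite[Theorem 8.6]{shi} reads
$$n^2h(T)=2d+2(nP\cdot O)-\sum\frac{i(m-i)}m,$$
where $i$ is the index of the component met by $nP$. The sum lies between $0$ and $\sum m/4=3d$. If $h(T)>0$ then $nP\neq O$, so $(nP\cdot O)\geq0$.
\end{proof}

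\begin{lemma}\label{lhodge}
Every horizontal curve $C\subset U$ satisfies $\nu(C)\leq d(C)h(C)$.
\end{lemma}
\begin{proof}
Take $Y$ and $H$ as in Lemma \ref{lH} and write $d=d(C)$. By (\ref{nu}) and adjunction, $\nu(C)\leq\overline C^2$. The class $\overline C-(d/n^2)H$ is orthogonal to $F$, so its square is at most $0$ by the Hodge index theorem. Hence
$$\overline C^2\leq\frac{2d}{n^2}\,H\cdot\overline C\leq d\,h(C)+\frac{3d^2}{n^2}.$$
Now let $n\to\infty$.
\end{proof}

Put $\kappa_0=1/5$ if $k=\C$, and $\kappa_0=1/p$ in characteristic $p$.

\begin{lemma}\label{lgap}
Only countably many irreducible horizontal curves $C\subset U$ have $h(C)<\kappa_0$.
\end{lemma}
\begin{proof}
For a prime $N>3$ different from the characteristic, let $Z_N\subset U$ be the curve of points of order $N$. It is the modular curve of $\Gamma(3)\cap\Gamma_1(N)$, and it is irreducible in every such characteristic \cite{dr}. We first show that
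\begin{equation}\label{gonZ}
\gon Z_N\geq\kappa_0(N^2-1)/2.
\end{equation}
Over $\C$, the gonality of a congruence modular curve is at least $7/800$ times the index of its group in $\mathrm{PSL}_2(\Z)$ \cite[Theorem 0.1]{abr}. Here the index is $12(N^2-1)$, and (\ref{gonZ}) follows.

In characteristic $p$, let $\alpha$ be the $q$-Frobenius morphism of the smooth projective model of $Z_N$, followed by the automorphism $[r]^{-1}$. It has degree $q$ and fixes the $(p-1)(N^2-1)$ points in the supersingular fibres. If $R$ is a function of degree $m>0$, then $R\neq R\circ\alpha$, as their degrees differ. The pullback of the diagonal of $\PP^1\times\PP^1$ under $(R,R\circ\alpha)$ has degree $(q+1)m$ and contains these fixed points. Since $(p-1)/(p^2+1)\geq1/(2p)$, we again get (\ref{gonZ}).

Now let $C$ be irreducible and horizontal, and choose a model $Y$ on which $\overline C$ avoids the nodes of $B$. There are countably many models, and each has countable Picard group. So it suffices to show that $h(C)\geq\kappa_0$ whenever $h^0(Y,\OO(\overline C))\geq2$. In that case there is a function $R$ on $Y$ with polar divisor $\overline C$. The zero divisor of $R-c$ has degree $d(C)$ on $F$ for every $c\in k$, so $R$ is non-constant on $Z_N$ for large $N$. Thus $\gon Z_N\leq\overline C\cdot\overline Z_N$.

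The branches of $Z_N$ at the boundary are $z=\zeta t^{3i/N}$, with $\zeta^N=1$ and $0\leq i<N$. For large $N$ those with $i\neq0$ pass through nodes of $B$, and those with $i=0$ meet $B$ in points where $z$ has order $N$. So for large $N$ the curves $\overline C$ and $\overline Z_N$ meet only in $U$. In particular $C$ is not the zero section, and Lemma \ref{lH} gives
$$\overline C\cdot\overline Z_N\leq(NP\cdot O)\leq\bigl(N^2h(C)+d(C)\bigr)/2.$$
Comparing with (\ref{gonZ}) as $N\to\infty$ finishes the proof.
\end{proof}

The next lemma is an inequality of Castelnuovo--Severi type, valid on any surface.

\begin{lemma}\label{lcs}
Let $Y$ be a smooth projective surface. Let $\overline T\subset Y\times\PP^1$ be a reduced curve whose projection $\psi$ to $\PP^1$ is finite, and let $f$ be its projection to $Y$. Suppose that some fibre of $\psi$, viewed as a subscheme of $Y$, is supported at the points $y_i$ and has length at most $a$ at each of them. Let $b$ be the blow-up of these points, with exceptional curves $E_i$. If $A$ is a real divisor on $Y$ such that $b^*A-2a\sum E_i$ is nef, then
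$$-2\chi(\OO_{\overline T})\leq\deg f^*(K_Y+2A).$$
\end{lemma}
\begin{proof}
After an arbitrarily small change of $A$, we may assume that $A$ is rational and that $b^*A-2a\sum E_i$ is ample. In characteristic 0 we spread out all the data over a finitely generated ring and pass to a general closed geometric fibre. This preserves the hypotheses and both sides of the inequality. So we may assume that the characteristic is positive.

Choose $m>0$ such that $mA$ is integral. Let $Q$ be a large power of the characteristic, let $l=m\lceil Q/m\rceil$ and let $L=\OO(lA)$. By Serre vanishing on the blow-up, $H^0(Y,L)$ surjects onto $\bigoplus L/\m_{y_i}^{2al}L$. Let $J$ be the ideal of the given fibre and $J^{[Q]}$ the ideal generated by the $Q$-th powers of its elements. If $u,v$ are local coordinates at $y_i$, then $u^a,v^a\in J$, so locally
$$\m_{y_i}^{2al}\subseteq(u^{aQ},v^{aQ})\subseteq J^{[Q]}.$$
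Thus $H^0(Y,L)$ surjects onto $L/J^{[Q]}L$.

Let $V$ be the direct image of $L$ under the absolute $Q$-Frobenius of $Y$. It is a vector bundle of rank $Q^2$, and we have just shown that $H^0(Y,V)$ surjects onto $V/JV$. The latter is a fibre of the vector bundle $\psi_*f^*V$ on $\PP^1$. This bundle is therefore generically generated by global sections, and so it is a sum of line bundles of non-negative degree. Hence
\begin{equation}\label{chiV}
0\leq\chi(f^*V)=\deg f^*V+Q^2\chi(\OO_{\overline T}).
\end{equation}

For every line bundle $M$ on $Y$, the projection formula gives $\chi(V\otimes M)=\chi(L\otimes M^Q)$. Expanding both sides by Riemann--Roch, we find the numerical equivalence
$$c_1(V)\equiv Q\,c_1(L)+\tfrac12(Q^2-Q)K_Y.$$
Substitute this in (\ref{chiV}), divide by $Q^2$ and let $Q\to\infty$.
\end{proof}

\begin{proposition}\label{pkey}
Let $T\subset U\times\PP^1$ be a horizontal curve. Suppose that the projection $\psi$ to $\PP^1$ is non-constant, with inseparable degree at most $a$, on each component, and let $\gamma$ be its total degree. Let $0<\kappa\leq\kappa_0$ and $0<\theta\leq1$. If the image in $U$ of each component has height at least $\kappa$, and $\nu(T)\geq\theta\,d(T)$, then
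$$\frac{h(T)}{d(T)}\geq\frac{\kappa\theta^2}{2^{12}a^2\gamma}.$$
\end{proposition}
\begin{proof}
Write $d=d(T)$, $h=h(T)$ and $G=\sqrt{\gamma/\kappa}\geq1$. Put
$$n=\left\lceil\max\left(3G,\sqrt{3d/h}\right)\right\rceil,$$
and take $Y$ and $H$ as in Lemma \ref{lH}.

A general fibre of $\psi$ on $\overline T$ is supported at no more than $\gamma$ points $y_i\in U$, and has length at most $a$ at each. As $k$ is uncountable, Lemma \ref{lgap} lets us choose the fibre so that every irreducible curve through some $y_i$ is either a smooth fibre of $\mu$ or a horizontal curve of height at least $\kappa$.

Let $C\subset Y$ be such a curve, with multiplicity $m_i$ at $y_i$. Put $m=\sum m_i$ and $x=H\cdot C$. By Lemma \ref{lH} and (\ref{logK}), the integer $x$ is at least $\kappa n^2/2$, and $K_Y\cdot C\leq3x$. By the Hodge index theorem, $C^2\leq x^2/n^2$. The genus formula now gives
$$\frac{m^2}\gamma-m\leq\sum m_i(m_i-1)\leq C^2+K_Y\cdot C+2\leq\frac{x^2}{n^2}+5x\leq\frac{11x^2}{\kappa n^2}.$$
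Hence $m\leq\gamma+\sqrt{11}\,Gx/n$. Moreover $\gamma=\kappa G^2\leq2G^2x/n^2\leq\frac23Gx/n$. Thus $m\leq4Gx/n$, which shows that $b^*H-\frac n{4G}\sum E_i$ is nef.

We apply Lemma \ref{lcs} with $A=(8aG/n)H$. Together with (\ref{nu}) and Lemma \ref{lH}, it yields
$$\theta d\leq\nu(T)\leq8aG\left(nh+\frac{3d}n\right).$$
Since $\sqrt{3d/h}\leq n\leq4G+\sqrt{3d/h}$, the right side is at most $32a(G^2h+G\sqrt{dh})$. So $u=G^2h/d$ satisfies $\theta\leq32a(u+\sqrt u)$, and therefore $u\geq(\theta/64a)^2$.
\end{proof}

\section{Heights in positive characteristic}

We keep the notation of Section 2, with $k$ of characteristic $p\geq5$. We say that a horizontal curve is \emph{separable} if $\mu$ is separable on each component. For such a curve the Hurwitz formula, with the four singular fibres removed, gives $e\geq2d$.

\begin{lemma}\label{lfrob}
Let $C\subset U$ be an irreducible separable horizontal curve with $h(C)>0$, and let $\varphi$ be a separable function of degree $\gamma$ on it. There is a separable horizontal curve $T\subset U\times\PP^1$, with reduced image $C'\subset U$, such that:\\
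a) $\nu(T)\geq d(T)/2$ and $\nu(C')\geq d(C')/2$;\\
b) all components have positive height, $h(C')\leq2p^4h(C)$ and $h(T)/d(T)\leq p^4h(C)/d(C)$;\\
c) the projection of $T$ to $\PP^1$ has degree at most $2p^3\gamma$, and on each component it is non-constant with inseparable degree at most $p^3$.
\end{lemma}
\begin{proof}
Let $S$ be the smooth projective model of $C$, let $P$ be the corresponding point and let $d=d(C)$. Let $u$ be the number of points of $S$ that lie above supersingular fibres and at which $\mu$ is unramified. There are at least four supersingular fibres, so the Hurwitz formula gives
$$e(C)\geq2d+(4d-u)/2.$$
If $u\leq d$, then $e(C)-3d\geq d/2$, and we take for $T$ the image of $(P,\varphi)$.

Suppose that $u>d$. Let $\sigma$ be the $q$-th power automorphism of $k$. Since $Y_0$ is defined over $\F_p$, conjugation by $\sigma$ gives a curve $S^\sigma$ with a point $P^\sigma$ and a function $\varphi^\sigma$, with the same heights and degrees as before. Let $T=T_1\cup T_2$, where $T_1$ and $T_2$ are the images in $U\times\PP^1$ of
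$$(r^2P,\ \varphi^{pq})\ \text{ on }S\qquad\text{and}\qquad(rP^\sigma,\ (\varphi^\sigma)^p)\ \text{ on }S^\sigma.$$
The ratio $h/d$ equals $p^4h(C)/d(C)$ on $T_1$ and $p^2h(C)/d(C)$ on $T_2$. In particular $T_1\neq T_2$, and their images in $U$ are also distinct. Parts b) and c) follow.

Put $d_i=d(T_i)$. As $\varphi$ is separable over $k(\mu)$, we have $k(\mu,\varphi^{pq})=k(\mu,\varphi^p)=k(\mu,\varphi)$. So $d_2/d_1$ is the degree of the separable extension $k(\mu,rP,\varphi)/k(\mu,r^2P,\varphi)$. Conjugates of $rP$ over the smaller field differ by $p$-torsion points, of which there are at most $p$. Hence $d_2\leq pd_1$.

Let $x\in S$ be one of the $u$ unramified points, lying above $\mu_0\in\F_q$. Then $x^\sigma\in S^\sigma$ also lies above $\mu_0$, and $t=\mu-\mu_0$ is a local parameter at both points. We expand everything in $t$. Since the $q$-Frobenius acts on this fibre as $[r]$, we have
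$$rP\equiv P^\sigma,\qquad\varphi^q\equiv\varphi^\sigma\pmod t$$
as $k[[t]]$-points of $U$ and of $\PP^1$. Multiplication by $p$ on the formal group is a power series in the $p$-th power of the parameter. Therefore
$$r^2P\equiv rP^\sigma,\qquad\varphi^{pq}\equiv(\varphi^\sigma)^p\pmod{t^p}.$$
In other words, the branch of $T_1$ given by $x$ and the branch of $T_2$ given by $x^\sigma$ agree modulo $t^p$.

The map from $S$ to the normalization of $T_1$ has degree $d/d_1$, so the $u$ points give more than $d_1$ different branches of $T_1$. For each of them choose one branch of $T_2$ as above. A regular function on $T$ has the same expansion modulo $t^p$ on the two branches. This imposes $p$ linear conditions on $\widetilde\OO_T$ for each chosen branch of $T_1$. All these conditions are independent, because the expansions on different branches of $T_1$ can be prescribed freely in $\widetilde\OO_T$. Hence $\delta(T)\geq pd_1$, and
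$$\nu(T)\geq-(d_1+d_2)+2pd_1\geq\frac{p-1}{p+1}(d_1+d_2)\geq\frac{d(T)}2.$$
The same argument with $\varphi$ omitted proves the inequality for $C'$.
\end{proof}

\begin{theorem}\label{tp}
Let $K$ be the function field of a smooth projective geometrically connected curve over a field $k$ of characteristic $p\geq5$. Let $E/K$ be an elliptic curve with non-constant $j$-invariant, such that $K/k(j)$ is separable. Then every point $P\in E(K)$ of infinite order satisfies
$$h_K(P)\geq\frac{\deg j}{(2p)^{20}\gon K}.$$
\end{theorem}
\begin{proof}
Extending $k$ preserves heights and degrees and does not increase the gonality. So we may assume that $k$ is uncountable and algebraically closed.

Let $C\subset U$ be any irreducible separable horizontal curve with $h(C)>0$. A function of least degree on $C$ is separable, so we can take $T$ and $C'$ from Lemma \ref{lfrob} with $\gamma=\gon C$. Lemma \ref{lhodge} gives $h(C')\geq1/2$, and hence
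$$h(C)\geq\kappa:=\frac1{4p^4}.$$
As this holds for every such $C$, it holds in particular for the components of $C'$. We can therefore apply Proposition \ref{pkey} to $T$, with this $\kappa$, with $\theta=1/2$ and with $a=p^3$. We obtain
\begin{equation}\label{hC}
\frac{h(C)}{d(C)}\geq\frac1{p^4}\cdot\frac{h(T)}{d(T)}\geq\frac1{(2p)^{17}\gon C}.
\end{equation}

Now let $L=K(E[3])$, a separable extension of $K$ of degree at most 24. Over $L$, the curve $E$ is a pullback of $U$, and $P$ defines a map to $U$ whose image is an irreducible separable horizontal curve $C$. We have
$$\frac{h(C)}{d(C)}=\frac{12\,h_K(P)}{\deg j},$$
which is positive because $j$ is non-constant and $P$ has infinite order. The gonality of a subfield of $L$ is at most that of $L$ \cite[Proposition A.1]{poo}, so $\gon C\leq24\gon K$. The theorem follows from (\ref{hC}), since $12\cdot24\leq(2p)^3$.
\end{proof}

For an algebraic point $P$ we write $h_K(P)=h_{K(P)}(P)/[K(P):K]$. Applying the theorem over $K(P)$ gives the following.

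\begin{corollary}
With $E/K$ as in Theorem \ref{tp}, every point $P$ of infinite order defined over a separable extension of $K$ satisfies
$$h_K(P)\geq\frac{\deg j}{(2p)^{20}\gon K(P)}\geq\frac{\deg j}{(2p)^{20}\,[K(P):K]\gon K}.$$
\end{corollary}

\textbf{Remark 1.} The exponent of the gonality is optimal, as one sees by dividing a fixed point by integers prime to $p$. We have not tried to optimize the dependence on $p$. The proof does not cover $p=2,3$ or inseparable $j$-invariants.

\section{Heights in characteristic zero}

In this section $k=\C$. For a finite extension $K$ of $\C(j)$, of genus $g$ and in which $j$ has $s$ distinct poles, put
$$\rho(K)=\frac{2g-2+s}{[K:\C(j)]}.$$
By the Hurwitz formula, $\rho$ does not decrease when $K$ is enlarged. For a point $P\neq O$ on the curve $E:y^2=x^3+Ax+B$, let $w(P)=Ax(P)/B$ be its Weber function. It depends only on the isomorphism class of $(E,P)$ over $\overline K$.

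\begin{theorem}\label{t0}
Let $E$ be an elliptic curve with non-constant $j$-invariant over a complex function field $K$, and let $P\in E(K)$ have infinite order. Put $K_0=\C(j,w(P))$ and suppose that $\rho(K_0)>1/4$. Then
$$h_K(P)\geq\frac{\theta^3}{6\cdot10^6}\cdot\frac{\deg j}{\gon K},\qquad\text{where }\theta=\min\bigl(1,\,12\rho(K_0)-3\bigr).$$
\end{theorem}
\begin{proof}
Put $\tau=A^3/B^2$, so that $j=6912\tau/(4\tau+27)$, and put $w=w(P)$. The pair $(E,P)$ is isomorphic to the curve
\begin{equation}\label{model}
(w^3+\tau w+\tau)\,y^2=x^3+\tau x+\tau
\end{equation}
with the point $(w,1)$, and this pair is defined over $K_0$. The ratio $h_K(P)/\deg j$ does not depend on the field, and $\gon K_0\leq\gon K$. So we may assume that $K=K_0$.

Let $L=K(E[3])$ and let $C\subset U$ be the curve defined by $P$, as in the proof of Theorem \ref{tp}. We claim that its function field $L'$ is all of $L$. The curve $C$ carries an elliptic curve $E'$ with a point $P'$, both defined over $L'$, and there is an isomorphism $\iota:(E,P)\to(E',P')$ over $L$. Hence $L'$ contains $j$ and $w$, and so contains $K$. Every conjugate of $\iota$ over $L'$ equals $\pm\iota$ and sends $P$ to $P'$. Since $2P\neq O$, it equals $\iota$. Thus $\iota$ is defined over $L'$, so $E[3]$ is rational over $L'$, and $L'=L$.

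Since $[L:\C(j)]=12\,d(C)$, we get
$$e(C)-3d(C)=(12\rho(L)-3)\,d(C)\geq\theta\,d(C).$$
So $\nu(C)\geq\theta\,d(C)$, and $h(C)\geq\theta$ by Lemma \ref{lhodge}.

Choose a non-constant $\varphi\in L$ of degree at most $24\gon K$, and let $T\subset U\times\PP^1$ be the image of $(P,\varphi)$. It is birational to $C$, so $\nu(T)\geq\theta\,d(T)$ as well. Proposition \ref{pkey}, with $a=1$ and $\kappa=\theta/5$, gives
$$\frac{12\,h_K(P)}{\deg j}=\frac{h(T)}{d(T)}\geq\frac{\theta^3}{5\cdot2^{12}\cdot24\gon K}.$$
It remains to note that $12\cdot5\cdot2^{12}\cdot24<6\cdot10^6$.
\end{proof}

\begin{corollary}\label{c0}
Let $E/K$ have non-constant $j$-invariant, and suppose that $\rho(K)\geq1/3$. Then every point $P\in E(\overline K)$ of infinite order with $K\subseteq\C(j,w(P))$ satisfies
$$h_K(P)\geq\frac{\deg j}{6\cdot10^6\,\gon K(P)}.$$
\end{corollary}
\begin{proof}
We have $\rho(\C(j,w(P)))\geq\rho(K)\geq1/3$, so Theorem \ref{t0} applies over $K(P)$ with $\theta=1$.
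\end{proof}

\textbf{Remark 2.} The hypothesis $\rho(K)\geq1/3$ holds for the general elliptic surface over $\PP^1$: if all singular fibres are of type $I_1$, then $\rho(K)=1-2/\deg j\geq5/6$. The exponent of the gonality in Corollary \ref{c0} is optimal. For example, take $K=\C(w)$ and $\tau=w^3$ in (\ref{model}), so that $\rho(K)=1/3$. The point $(w,1)$ has positive height, by Lemma \ref{lhodge} applied as in the proof of Theorem \ref{t0}. All its division points satisfy the hypothesis of the corollary, and for them $h_K(P)\gon K(P)$ is bounded.

\medskip

\textbf{Remark 3.} We have not proved (\ref{main}) over $\C$ when $\rho(K_0)\leq1/4$. The number $1/4$ comes from (\ref{logK}). Reducing modulo a large prime and using Theorem \ref{tp} does not give a uniform constant, while modulo a small prime the curve $C$ may degenerate into torsion curves and fibres.

\end{document}
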